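\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\K}{\mathrm{Kl}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\ba}{\bm{\alpha}}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\ssum}{\mathop{\sum\nolimits^*}}
\let\ve=\varepsilon
\let\ol=\overline
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Bilinear forms with Kloosterman sums over small sets]{Bilinear forms with Kloosterman sums over small sets\\ and Hecke eigenvalues in progressions}
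\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every modulus $q$ and every $\eta>0$, we obtain a power saving for bilinear forms with Kloosterman sums in which one variable runs over an interval slightly shorter than $q^{1/2}$ and the other over an arbitrary set of $q^{\eta}$ residue classes. For prime $q$, earlier bounds required $\eta>1/4$. As an application, Hecke eigenvalues cancel in arithmetic progressions to any modulus $q\le x^{2/3+\delta}$, with $\delta=\delta(\eta)>0$, in all but $q^{\eta}$ of the reduced classes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bilinear forms with Kloosterman sums}
Summation and trace formulas reduce many questions about automorphic forms to the estimation of
\[
\mB(\ba,\bb)=\sum_{m\in\mM}\sum_{n\in\mN}\alpha_m\beta_n\K(cmn;q),\qquad
\K(a;q)=q^{-\frac12}\ssum_{x\bmod q}e_q(ax+\ol x).
\]
Here $(c,q)=1$, the coefficients are arbitrary complex numbers, $\mM$ is a set of $M\ge1$ residue classes modulo $q$, and $\mN$ is an interval of $N\ge1$ integers. Weil's bound $|\K(a;q)|\le\tau(q)$ gives the trivial estimate $q^\ve\|\ba\|_2\|\bb\|_2(MN)^{1/2}$.

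Completing the sum over $n$ saves a power of $q$ once $M\ge q^\eta$ and $N\ge q^{1/2+\eta}$; see \cite[Theorem 1.17]{FKM14} for prime $q$. Just above the P\'olya--Vinogradov threshold $N=q^{1/2}$, the set $\mM$ may therefore be very small. At and below the threshold, the known results ask much more of $M$.

For prime $q$, the threshold was crossed by Kowalski, Michel and Sawin \cite{KMS17}, who later reached the range $MN\ge q^{3/4+\eta}$ \cite{KMS20}. Fouvry, Kowalski, Michel and Sawin \cite{FKMS} obtain this range for arbitrary sets $\mM$. At $N=q^{1/2}$ it requires $M>q^{1/4}$.

General moduli were treated by Pascadi \cite{Pas} and by Mili\'cevi\'c, Qin and Wu \cite{MQW}. For initial intervals satisfying certain size conditions, \cite[Theorem 1.1]{MQW} improves the trivial estimate by the factor
\[
M^{-\frac12}q^{\frac16}+M^{-\frac3{25}}N^{-\frac3{10}}q^{\frac15}+(MN)^{-\frac3{16}}q^{\frac{11}{64}},
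\]
which at $N=q^{1/2}$ requires $M>q^{5/12}$. Blomer and Pascadi \cite{BP} have since saved $q^{-1/32}$ at $M=N=q^{1/2}$, and their bound is nontrivial down to $M=N=q^{13/28+\ve}$. Much smaller $M$ are allowed in \cite[Theorem 5]{BM} and \cite[Theorem 2.1]{MQW}, provided that $q$ has a divisor of suitable size.

Our main result shows that any positive power of $q$ is enough for $M$, whatever the modulus and whatever the set $\mM$.

\begin{theorem}\label{thmmain}
Let $q$ and $l$ be positive integers and $(c,q)=1$. For any set $\mM\subset\Z/q\Z$ of $M$ elements and any interval $\mN$ of $N$ integers,
\begin{equation}\label{eqmain}
\mB(\ba,\bb)\ll q^\ve\|\ba\|_2\|\bb\|_2(MN)^{\frac12}
\Big(M^{-\frac12}q^{\frac2l}+q^{-\frac1{32l^3}}\Big)\Big(1+N^{-\frac12}q^{\frac14}\Big).
\end{equation}
In particular, the saving is $q^{-1/(64l^3)+\ve}$ whenever
\[
M\ge q^{\frac5l},\qquad N\ge q^{\frac12-\frac1{32l^3}}.
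\]
\end{theorem}

For squarefree moduli and $\mM=[1,M]$, the method gives much better exponents.

\begin{theorem}\label{thmsf}
Let $q$ be squarefree, $(c,q)=1$, and let $r\ge2$ be an integer. If $\mM=\{1,\dots,M\}$ with $M\le\min(N,q^{1/2})$, then
\begin{equation}\label{eqsf}
\mB(\ba,\bb)\ll q^\ve\|\ba\|_2\|\bb\|_2(MN)^{\frac12}
\bigg(M^{-\frac12}+N^{-\frac12}q^{\frac14}\Big(\frac N{M^r}+\frac N{Mq^{1/2}}\Big)^{\frac1{4r}}\bigg).
\end{equation}
\end{theorem}

\begin{remark}
For $r\ge3$ and $M=q^{1/(2r-2)}$, the bound \eqref{eqsf} saves a power of $q$ when
\[
N\ge q^{\frac12-\frac1{(2r-1)(2r-2)}+\eta}.
\]
The first two thresholds are $(M,N)=(q^{1/4},q^{9/20})$ and $(q^{1/6},q^{10/21})$, where $MN=q^{7/10}$ and $q^{9/14}$. For large $l$ and $r$, both theorems give power savings with $M,N<q^{1/2}$ and with the exponent of $MN$ arbitrarily close to $1/2$.
\end{remark}

\begin{remark}
For intervals one expects a power saving whenever $M,N\ge q^\eta$. We do not prove this. Our first step loses a factor $q^{1/2}/N$, and the later steps recover only a small power of $M$. In the balanced case $M=N$, the bound \eqref{eqsf} needs $N>q^{2/5}$, which for prime $q$ is short of the range in \cite{KMS20}. The constants in \eqref{eqmain} have not been optimized.
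\end{remark}

\subsection{Hecke eigenvalues in arithmetic progressions}
Let $\lambda(n)$ be the normalized Hecke eigenvalues of a fixed holomorphic or Maa{\ss} cuspidal eigenform of level $1$. Fix $\Phi\in C_c^\infty(0,\infty)$ and put
\[
E(x;q,a)=\sum_{n\equiv a\bmod q}\lambda(n)\Phi(n/x).
\]
For $(a,q)=1$ and $q\le x$, Voronoi summation and Weil's bound give $E(x;q,a)\ll q^{1/2}x^\ve$. This is smaller than $x/q$ for $q\le x^{2/3-\ve}$, the range found by Selberg and Hooley for the divisor function. For that function one can go further on average over an interval of classes, using bilinear forms with a smooth variable \cite{KSWX}. Theorem~\ref{thmmain} needs no smooth variable, and it leaves very few exceptional classes.

\begin{theorem}\label{thmAP}
Let $l$ be a positive integer and $\delta=1/(160l^3)$. For every $q\le x^{2/3+\delta}$, the bound
\[
E(x;q,a)\ll x^{1-\delta}/q
\]
holds for all reduced classes $a\bmod q$ with at most $q^{5/l}$ exceptions.
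\end{theorem}

\subsection{Notation}
We put $e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$. A star restricts a sum to invertible classes, and $\ol x$ is the inverse of such a class. The letter $\ve$ stands for a small positive number, not always the same. Implied constants may depend on $\ve$, $l$ and $r$, and in Theorem~\ref{thmAP} also on the cusp form and $\Phi$. We freely use the divisor bound, the estimate $\sum_{1\le h\le H}(h,q)\le\tau(q)H$, and the relation
\begin{equation}\label{eqmult}
\K(a;q_1q_2)=\K(a\ol q_2^{\,2};q_1)\K(a\ol q_1^{\,2};q_2),\qquad (q_1,q_2)=1.
\end{equation}

\section{Outline of the treatment of bilinear forms}

Theorem~\ref{thmmain} rests on two estimates, one for sets that lie in a single class modulo a divisor of $q$ and one for sets that are spread out modulo each prime factor. They are stated in \S\ref{secstate}, combined in \S\ref{seccombine}, and explained informally in \S\ref{secsketch}.

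\subsection{Estimates in the concentrated and separated regimes}\label{secstate}
Modulo a squarefull number, a Kloosterman sum is a combination of additive characters of square roots. We build this into the quantity to be estimated.

A \emph{splitting} of $Q$ is a factorization $Q=q_1q_2$ with $q_1$ squarefree and $(q_1,q_2)=1$. A set $\mX\subset\Z/Q\Z$ is \emph{admissible} if its elements are coprime to $q_1$. For $\ba$ supported on such a set and $(b,q_2)=1$, let
\begin{equation}\label{eqSigma}
\Sigma(\ba)=\sum_{n\in\mN}\ \ssum_{\substack{y\bmod q_2\\ by^2\equiv n\bmod q_2}}
\Big|\sum_{a\in\mX}\alpha_a\K(an;q_1)e_{q_2}(ay)\Big|^2 .
\end{equation}
Let $\Delta(\mX)$ be the supremum of $\Sigma(\ba)$ over $\|\ba\|_2\le1$, over $b$, and over intervals $\mN$ of at most $N$ integers. The sum over $y$ has $O(Q^\ve)$ terms, so the triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eqsub}
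\Delta(\mX\cup\mY)\le\Delta(\mX)+\Delta(\mY),\qquad \Delta(\mX)\ll Q^\ve N|\mX|.
\end{equation}

The first estimate is a version, for arbitrary sets, of the reduction of the modulus in \cite[Theorem 5]{BM} and \cite[Theorem 2.1]{MQW}.

\begin{theorem}\label{thmconc}
Let $s\mid Q$, and let $\mX$ be an admissible set contained in one class modulo $s$. There are a splitting of $Q/s$ and a set $\mX'$ admissible for it such that
\begin{equation}\label{eqreduce}
|\mX'|=|\mX|,\qquad\Delta(\mX)\ll Q^\ve\Delta(\mX').
\end{equation}
Moreover,
\begin{equation}\label{eqconc}
\Delta(\mX)\ll Q^\ve\big(N+|\mX|(Q/s)^{\frac12}\big).
\end{equation}
\end{theorem}

For $U\ge1$, call an admissible set \emph{$U$-separated} if any two distinct elements $a,a'$ satisfy
\begin{equation}\label{eqsep}
(a-a',q_2)=1,\qquad (au^2-a'u'^2,q_1)=1\quad\text{for all integers }1\le u,u'\le U.
\end{equation}
In particular, $(a-a',Q)=1$.

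\begin{theorem}\label{thmsep}
Let $l$ be a positive integer and $U\ge1$. Suppose that $Q\le U^{2l}$ and that every prime factor of $Q$ exceeds $2U$. Then every $U$-separated set $\mX$ satisfies
\[
\Delta(\mX)\ll U^\ve\big(N+Q^{\frac12}\big)\Big(U^4+|\mX|U^{-\frac1{8l^2}}\Big).
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thmmain}}\label{seccombine}
We recall the classical evaluations of Kloosterman sums. If $p\mid a$, then $\K(a;p)=-p^{-1/2}$ and $\K(a;p^k)=0$ for $k\ge2$. Hence, for $d=(m,q)$, the sum $\K(mn;q)$ vanishes unless every prime factor of $d$ divides $q$ exactly once. In that case
\begin{equation}\label{eqnoncop}
\K(mn;q)=\mu(d)d^{-\frac12}\K(\ol d^{\,2}mn;q/d).
\end{equation}
If $q_2$ is squarefull, and is either odd or divisible by $2^8$, then
\begin{equation}\label{eqSalie}
\K(a;q_2)=\ssum_{\substack{w\bmod q_2\\ w^2\equiv a\bmod q_2}}\gamma(w)e_{q_2}(2w),
\end{equation}
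where $|\gamma(w)|\le1$ and $\gamma(w)$ depends only on $q_2$ and on the class of $w$ modulo squares of units. For odd prime powers this is \cite[(12.39)]{IK}, for powers of $2$ see \cite[Lemma 3.3]{MQW}, and the general case follows from \eqref{eqmult}.

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Replacing $\mM$ by $c\mM$, we may take $c=1$. Put $U=q^{1/(2l)}$. We must show that the squared operator norm of the matrix $(\K(mn;q))_{m\in\mM,n\in\mN}$ is $O(q^\ve\mathscr D(q))$, where
\begin{equation}\label{eqD}
\mathscr D(q)=\big(N+q^{\frac12}\big)\Big(q^{\frac4l}+Mq^{-\frac1{16l^3}}\Big)
=\big(N+q^{\frac12}\big)\Big(U^8+MU^{-\frac1{8l^2}}\Big).
\end{equation}
The squared norm is subadditive in $\mM$, so we may cut $\mM$ into $O(q^\ve)$ parts. We first fix $d=(m,q)$. In \eqref{eqnoncop} the classes $m$ are distinct units modulo $q/d$, and $d^{-1}\mathscr D(q/d)\le\mathscr D(q)$. It is therefore enough to treat $\mM\subset(\Z/q\Z)^\times$.

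Let $2^k\parallel q$. Put $t=2^k$ if $k\le7$ and $t=1$ otherwise. Write $Q=q/t=q_1q_2$, where $q_1$ is the product of the primes dividing $Q$ exactly once. By \eqref{eqmult}, there are units $c_0,c_1,c_2$ with
\[
\K(mn;q)=\K(c_0mn;t)\K(c_1mn;q_1)\K(c_2mn;q_2).
\]
After another partition into $O(q^\ve)$ parts, we may assume that $m\bmod t$ is fixed and that $c_2m\equiv\ol bx_m^2\pmod{q_2}$, with $b$ fixed and all $x_m$ in one class modulo squares. Substituting $w=x_my$ in \eqref{eqSalie} gives
\[
\K(c_2mn;q_2)=\ssum_{by^2\equiv n\bmod q_2}\gamma(x_my)e_{q_2}(2x_my).
\]
Both $\gamma(x_my)$ and $\K(c_0mn;t)$ are bounded and independent of $m$.

Define $a_m\bmod Q$ by $a_m\equiv c_1m\pmod{q_1}$ and $a_m\equiv2x_m\pmod{q_2}$. Since $q_2$ is odd or divisible by $4$, the class $2x_m$ determines $x_m^2$ modulo $q_2$. Thus the $a_m$ are distinct, and they form an admissible set $\mX$. By the Cauchy--Schwarz inequality in $y$, it remains to prove that $\Delta(\mX)\ll q^\ve\mathscr D(q)$.

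Let $\rho$ be the largest divisor of $Q$ composed of primes $p\le2U$.

\emph{Case I: $\rho>U$.} Multiplying together prime factors of $\rho$ one at a time, we find $s\mid\rho$ with $U<s\le2U^2$. Summing \eqref{eqconc} over the classes modulo $s$ gives
\[
\Delta(\mX)\ll q^\ve\big(U^2N+Mq^{\frac12}U^{-\frac12}\big)\ll q^\ve\mathscr D(q).
\]

\emph{Case II: $\rho\le U$.} We apply \eqref{eqreduce} to each class modulo $\rho$. This bounds $\Delta(\mX)$ by $q^\ve\sum\Delta(\mX')$, where the sum is over at most $U$ sets $\mX'$ of total size at most $M$. Their modulus $Q'=Q/\rho$ has at most $2l$ prime factors, all larger than $2U$.

Fix one such $\mX'$. As long as some class modulo some prime $p\mid Q'$ contains at least $U$ of the remaining elements, we remove those elements. By \eqref{eqconc} with $s=p$, each removed set $\mY$ satisfies
\[
\Delta(\mY)\ll q^\ve|\mY|\big(N+q^{\frac12}\big)U^{-\frac12}.
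\]
Join two of the surviving elements by an edge if they violate \eqref{eqsep}. Given $a$, $p$, $u$ and $u'$, a violation at $p$ determines $a'\bmod p$. Every vertex therefore has degree at most $2lU^3$, and a greedy colouring divides the survivors into $O(U^3)$ sets that are $U$-separated. Theorem~\ref{thmsep} and \eqref{eqsub} now give
\[
\Delta(\mX')\ll q^\ve\big(N+q^{\frac12}\big)\Big(U^7+|\mX'|U^{-\frac1{8l^2}}\Big).
\]
Summing over $\mX'$ finishes the proof.
\end{proof}

\subsection{Sketch of the argument for separated sets}\label{secsketch}
Suppose that $q$ is prime, that $N\approx q^{1/2}$, and that $\mB(\ba,\bb)$ has no cancellation. After Cauchy--Schwarz and completion, we meet the Fourier transform of $n\mapsto\K(mn;q)\K(m'n;q)$ at frequencies $h\le q^{1/2}$. The P\'olya--Vinogradov method bounds this transform by $O(q^{1/2})$. We use its value, which is essentially
\[
q^{\frac12}e_q\big(-(m+m')\ol h\big)\K(mm'\ol h^{\,2};q).
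\]
This classical identity is a finite analogue of Weber's second exponential integral. It reflects the $\mathrm{SL}_2$ structure that is used in a different way in \cite{Pas,BP}.

It follows that $m\mapsto\alpha_m\K(mz;q)$ correlates with some additive character for about $Mq^{1/2}$ pairs $(m',h)$, where $z=m'\ol h^{\,2}$. These pairs produce many more than $q^{1/2}$ distinct values of $z$. A high moment in $z$ shows that only about $q^{1/2}$ values can have this property, even though the character may depend on $z$. This contradiction is the source of the saving.

The last step fails for squarefull moduli, where the sums $\K(mz;q)$ for different $m$ need not behave independently. To cover them, we use positivity to restrict the frequencies to products $h=uv$ with $u$ a small prime, and we take a further moment in $u$.

\section{Bilinear forms for concentrated sets}

\subsection{Correlations of Kloosterman sums}
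For squarefree $q$, let $\varpi_q(n)=\prod_{p\mid(n,q)}(p+1)$. This weight is at least $1$, and it makes the following identity exact.

\begin{lemma}\label{lemWeber}
Let $q$ be squarefree and $(aa',q)=1$, and put
\[
C(a,a',h;q)=\sum_{n\bmod q}\varpi_q(n)\K(an;q)\K(a'n;q)e_q(hn).
\]
Write $d=(h,q)$ and $h=dv$. Then $C(a,a',h;q)=0$ unless $a\equiv a'\pmod d$, in which case
\[
C(a,a',h;q)=(dq)^{\frac12}e_{q/d}\big(-(a+a')\ol{d^2v}\big)\K\big(aa'\ol{d^4v^2};q/d\big).
\]
\end{lemma}

\begin{proof}
Let $q=p$ be prime. The extra weight at $n=0$ contributes $p\K(0;p)^2=1$. Opening the Kloosterman sums and summing over $n$, we get
\[
C(a,a',h;p)=1+\ssum_{\substack{x,y\bmod p\\ x+y\equiv-h}}e_p(a\ol x+a'\ol y).
\]
If $p\mid h$, this equals $p$ when $a\equiv a'$ and $0$ otherwise. If $p\nmid h$, put $t=y\ol x$. Then $t$ runs over the units other than $-1$, with $\ol x=-\ol h(1+t)$ and $\ol y=-\ol h(1+\ol t)$. The missing term $t=-1$ would contribute $1$, so
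\begin{align*}
C(a,a',h;p)&=e_p\big(-(a+a')\ol h\big)\ssum_{t\bmod p}e_p\big(-\ol h(at+a'\ol t)\big)\\
&=p^{\frac12}e_p\big(-(a+a')\ol h\big)\K(aa'\ol h^{\,2};p).
\end{align*}
For a factorization $q=st$, the relation \eqref{eqmult} gives
\[
C(a,a',h;st)=C(a\ol t^{\,2},a'\ol t^{\,2},h\ol t;s)\,C(a\ol s^{\,2},a'\ol s^{\,2},h\ol s;t).
\]
This proves the cases $d=1$ and $d=q$. The choice $s=d$ then proves the general case.
\end{proof}

\subsection{Completion along a progression of frequencies}
In the setting of \eqref{eqSigma}, define a nonnegative function modulo $Q$ by
\[
g(n)=\varpi_{q_1}(n)\sum_{\substack{y\bmod q_2\\ by^2\equiv n\bmod q_2}}
\Big|\sum_{a\in\mX}\alpha_a\K(an;q_1)e_{q_2}(ay)\Big|^2,
\]
where $y$ is no longer required to be a unit. Then $\Sigma(\ba)\le\sum_{n\in\mN}g(n)$. The Chinese remainder theorem gives
\begin{equation}\label{eqghat}
\widehat g(h):=\sum_{n\bmod Q}g(n)e_Q(hn)
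=\sum_{a,a'\in\mX}\alpha_a\ol{\alpha_{a'}}\,C(a,a',h\ol q_2;q_1)\,\mathcal G(hb\ol q_1,a-a'),
\end{equation}
with $\mathcal G(k,t)=\sum_{y\bmod q_2}e_{q_2}(ky^2+ty)$.

This Gauss sum vanishes unless $(k,q_2)\mid t$, and $|\mathcal G(k,t)|^2\le2q_2(k,q_2)$. When $(2k,q_2)=1$, we also have
\begin{equation}\label{eqGauss}
\mathcal G(k,t)=e_{q_2}(-\ol{4k}\,t^2)\,\mathcal G(k,0),\qquad|\mathcal G(k,0)|=q_2^{1/2}.
\end{equation}
Together with Lemma~\ref{lemWeber}, these facts show that $\widehat g(0)=Q\|\ba\|_2^2$ and
\begin{equation}\label{eqgbound}
\widehat g(h)\ll Q^{\frac12+\ve}(h,Q)^{\frac12}\sum_{a\equiv a'\bmod (h,Q)}|\alpha_a\alpha_{a'}|.
\end{equation}

\begin{lemma}\label{lemcomplete}
If $u$ and $V$ are positive integers with $2uVN\le Q$, then
\[
\Sigma(\ba)\ll\frac QV\|\ba\|_2^2+\frac1V\sum_{1\le v\le V}|\widehat g(uv)|.
\]
\end{lemma}

\begin{proof}
The Fej\'er kernel
\[
F(t)=\Big|\frac1V\sum_{j=1}^Ve(jt)\Big|^2=\frac1V\sum_{|v|<V}\Big(1-\frac{|v|}V\Big)e(vt)
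\]
is at least $4/\pi^2$ for $|t|\le1/(2V)$. If $\mN\subset(N_0,N_0+N]$ with $N_0\in\Z$, it follows that
\[
\Sigma(\ba)\ll\sum_{n\bmod Q}g(n)F\big(u(n-N_0)/Q\big).
\]
Now expand $F$ and use $|\widehat g(-h)|=|\widehat g(h)|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmconc}}
Write $s=s_1s_2$ with $s_i\mid q_i$, and let $\mX$ lie in the class of $a_0$ modulo $s$. By \eqref{eqmult}, $\K(an;q_1)$ is the product of $\K(a\ol s_1^{\,2}n;q_1/s_1)$ and a factor of size $O(Q^\ve)$ that does not depend on $a\in\mX$. Similarly,
\[
e_{q_2}(ay)=e_{q_2}(a_0y)\,e_{q_2/s_2}\big(y(a-a_0)/s_2\big).
\]
Send $a$ to the class modulo $Q/s$ that is $a\ol s_1^{\,2}$ modulo $q_1/s_1$ and $(a-a_0)/s_2$ modulo $q_2/s_2$. This map is injective on $\mX$; let $\mX'$ be its image. Each of the $O(Q^\ve)$ values of $y$ in \eqref{eqSigma} reduces to a unit solution of $by^2\equiv n\pmod{q_2/s_2}$. This proves \eqref{eqreduce}.

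It is now enough to prove \eqref{eqconc} for $s=1$. If $N>Q/2$, then
\[
\Sigma(\ba)\le\lceil N/Q\rceil\widehat g(0)\ll N\|\ba\|_2^2.
\]
Otherwise, we apply Lemma~\ref{lemcomplete} with $u=1$ and $V=\lfloor Q/(2N)\rfloor$. By \eqref{eqgbound},
\[
\Sigma(\ba)\ll N\|\ba\|_2^2+Q^{\frac12+\ve}|\mX|\|\ba\|_2^2\,\frac1V\sum_{v\le V}(v,Q)^{\frac12},
\]
and \eqref{eqconc} follows.\qed

\section{Bilinear forms for separated sets}

\subsection{Auxiliary estimates}
We begin by passing to bounded coefficients.

\begin{lemma}\label{lembounded}
Suppose that $\Sigma(\ba)\le D|\mA|$ whenever $\ba$ is bounded by $1$ and supported on a set $\mA\subset\mX$. Then $\Sigma(\ba)\ll D\log^2(2Q)\|\ba\|_2^2$ for all $\ba$ supported on $\mX$.
\end{lemma}

\begin{proof}
Let $\|\ba\|_2=1$, and let $J\ge0$ be the least integer with $4^J\ge Q$. For $0\le j<J$, at most $4^{j+1}$ coefficients satisfy $2^{-j-1}<|\alpha_a|\le2^{-j}$, so this piece of $\ba$ has $\Sigma\le4D$. The other coefficients are at most $Q^{-1/2}$ in size, and they form a piece with $\Sigma\le D$. Apply the triangle inequality to $\Sigma^{1/2}$.
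\end{proof}

Our only input from algebraic geometry, beyond Weil's bound, is a sum of products in one variable.

\begin{lemma}\label{lemprod}
For squarefree $q$ and units $b_1,\dots,b_k$ modulo $q$,
\[
\ssum_{z\bmod q}\prod_{i=1}^k\K(b_iz;q)\ll_kq^{\frac12+\ve}\prod_{i=2}^k(b_i-b_1,q)^{\frac12}.
\]
\end{lemma}

\begin{proof}
By \eqref{eqmult} and a rescaling of $z$, the sum is the product of the corresponding sums modulo the primes $p\mid q$. Each of these is at most $2^kp$ in absolute value. By \cite[Corollary 1.6]{FKM15}, applied to the Kloosterman sheaf, it is $O_k(p^{1/2})$ if some class modulo $p$ occurs an odd number of times among the $b_i$. This happens whenever $p\nmid\prod_{i\ge2}(b_i-b_1)$.
\end{proof}

Next we merge a variable from an arbitrary set with a frequency. This use of H\"older's inequality is in the tradition of Burgess and Karatsuba; compare the trilinear bound in \cite{FKMS}. Given a splitting $Q=q_1q_2$, let $[v]$ be the class that is $v^2$ modulo $q_1$ and $v$ modulo $q_2$. For $\mZ\subset(\Z/Q\Z)^\times$, let $\mathsf E(\mZ)$ be the number of solutions of $z_1z_2=z_3z_4$ in $\mZ$. Trivially $\mathsf E(\mZ)\le|\mZ|^3$.

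\begin{lemma}\label{lemmerge}
Let $\mZ\subset(\Z/Q\Z)^\times$ have $Z\ge1$ elements. For $V\ge1$, an integer $k\ge1$, and a function $F\ge0$ on $(\Z/Q\Z)^\times$,
\[
\frac1{ZV}\sum_{z\in\mZ}\sum_{\substack{v\le V\\(v,Q)=1}}F\big(z\ol{[v]}\big)
\ll Q^\ve\bigg(\Big(\frac1Q+\frac{\mathsf E(\mZ)^{1/2}}{Z^2V}\Big)\ssum_{x\bmod Q}F(x)^{2k}\bigg)^{\frac1{2k}}.
\]
\end{lemma}

\begin{proof}
Let $\nu(x)$ count the pairs $(z,v)$ with $z\ol{[v]}=x$. For a character $\chi$ modulo $Q$, put $\widetilde\chi(v)=\chi([v])$. Orthogonality gives
\[
\sum_x\nu(x)^2=\frac1{\varphi(Q)}\sum_\chi\Big|\sum_{z\in\mZ}\chi(z)\Big|^2\Big|\sum_{v\le V}\widetilde\chi(v)\Big|^2 .
\]
The homomorphism $\chi\mapsto\widetilde\chi$ has a kernel of size $O(Q^\ve)$, and the characters in the kernel contribute $O(Q^{\ve-1}Z^2V^2)$. For the others we use the Cauchy--Schwarz inequality and the bound of Cochrane and Shi \cite{CS},
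\[
\frac1{\varphi(Q)}\sum_{\psi\ne\psi_0}\Big|\sum_{v\le V}\psi(v)\Big|^4\ll Q^\ve V^2,
\]
which holds for every modulus. They contribute $O(Q^\ve\mathsf E(\mZ)^{1/2}V)$. Since $\sum\nu\le ZV$, the lemma follows from
\[
\sum\nu F\le\Big(\sum\nu\Big)^{1-\frac1k}\Big(\sum\nu^2\Big)^{\frac1{2k}}\Big(\sum F^{2k}\Big)^{\frac1{2k}}.\qedhere
\]
\end{proof}

Let $\mU$ be the set of primes in $(U/2,U]$. The following argument is due to Karatsuba \cite{Kar}; see \cite{BG} for refinements.

\begin{lemma}\label{lemrecip}
Let $U\ge2l$, and let $d\ge1$ have no prime factor in $\mU$. The number $J_l(d)$ of solutions of
\[
\ol u_1+\dots+\ol u_l\equiv\ol u_{l+1}+\dots+\ol u_{2l}\pmod d,\qquad u_j\in\mU,
\]
satisfies $J_l(d)\ll U^l+U^{2l+1/2}d^{-1/2}$.
\end{lemma}

\begin{proof}
Let $k\in\{0,\dots,l\}$ be the largest integer with $kU^{2k-1}<d$, and put $J_0(d)=1$. The formula
\[
J_l(d)=\frac1d\sum_{t\bmod d}\Big|\sum_{u\in\mU}e_d(t\ol u)\Big|^{2l}
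\]
shows that $J_l(d)\le U^{2l-2k}J_k(d)$. After clearing denominators, the congruence counted by $J_k(d)$ becomes an equation. It has the form $\sum_{u\in\mU}n_u/u=0$ with integers $|n_u|\le k<u$, which forces every $n_u$ to vanish. Hence $J_k(d)\ll U^k$ and $J_l(d)\ll U^{2l-k}$. Either $k=l$, or else $d\le lU^{2k+1}$ and $U^{-k}\ll(U/d)^{1/2}$.
\end{proof}

\subsection{Cancellation in the frequency sum}
We now assume the hypotheses of Theorem~\ref{thmsep}. If $U$ is bounded in terms of $l$, or if $Q<U^4$, the theorem follows from \eqref{eqsub}. So let $U$ be large and $Q\ge U^4$. Then $Q$ is odd, $|\mU|\gg U/\log U$, and
\[
V:=\big\lfloor Q^{\frac12}/(2U)\big\rfloor\asymp Q^{\frac12}/U.
\]

\begin{lemma}\label{lemfreq}
Let $r\le l$, and let $a_1,\dots,a_{2r}\in\mX$ be a tuple in which some entry occurs exactly once. Put $G(z)=\prod_{i}\K(a_iz;q_1)$. For any admissible set $\mZ$ of $A\ge U^4$ elements,
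\[
\sum_{z\in\mZ}\sum_{\substack{v\le V\\(v,Q)=1}}\Big|\sum_{u\in\mU}G\big(z\,\ol{uv}^{\,2}\big)e_{q_2}(z\,\ol{uv})\Big|
\ll AVU^{1-\frac1{4l}+\ve}.
\]
\end{lemma}

\begin{proof}
It suffices to treat the elements with a given value of $(z,q_2)=q_2/d$. Suppose there are $Z\ge1$ of them, and put $Q'=q_1d$. Send each such $z$ to the class $z'$ that is $z$ modulo $q_1$ and $zd/q_2$ modulo $d$. The $z'$ are distinct units modulo $Q'$, so $Z\le Q'$. For the splitting $Q'=q_1d$, the summand is $F(z'\ol{[v]})$, where
\[
F(x)=\Big|\sum_{u\in\mU}G(x\ol u^{\,2})e_d(x\ol u)\Big|.
\]
By positivity we may relax $(v,Q)=1$ to $(v,Q')=1$.

To bound the $2l$-th moment of $F$, we let $x\bmod d$ run over all classes. Since $G$ is real, this gives
\[
\ssum_{x\bmod Q'}F(x)^{2l}\le d\sum_{\bm u}\Big|\ssum_{x\bmod q_1}\prod_{i=1}^{2r}\prod_{j=1}^{2l}\K(a_i\ol u_j^{\,2}x;q_1)\Big|,
\]
where $\bm u$ runs over the solutions counted by $J_l(d)$. There are $O(U^l)$ tuples $\bm u$ in which no entry occurs exactly once, and they contribute $O(Q'U^{l+\ve})$.

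For any other $\bm u$, choose entries $a_{i_0}$ and $u_{j_0}$ that occur exactly once. Suppose that $p\mid q_1$ and $a_i\ol u_j^{\,2}\equiv a_{i_0}\ol u_{j_0}^{\,2}\pmod p$. Then \eqref{eqsep} forces $i=i_0$, and $p>2U$ forces $j=j_0$. By Lemma~\ref{lemprod}, the sum over $x$ is $O(q_1^{1/2+\ve})$. Using Lemma~\ref{lemrecip} and $Q'\le U^{2l}$, we obtain
\[
\ssum_{x\bmod Q'}F(x)^{2l}\ll U^\ve\big(Q'U^l+dq_1^{\frac12}J_l(d)\big)\ll Q'^{\frac12}U^{2l+\frac12+\ve}.
\]

We apply Lemma~\ref{lemmerge} with $k=l$ and the trivial bound for $\mathsf E$. Since
\[
\Big(\frac1{Q'}+\frac1{Z^{1/2}V}\Big)Q'^{\frac12}\ll Z^{-\frac12}U,
\]
the sum in question is
\[
\ll ZVU^{1+\ve}\Big(\frac{U^3}Z\Big)^{\frac1{4l}}\le AVU^{1+\ve}\Big(\frac{U^3}A\Big)^{\frac1{4l}}\le AVU^{1-\frac1{4l}+\ve}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thmsep}}
Cutting $\mN$ into $O(1+NQ^{-1/2})$ intervals, we may assume $N\le Q^{1/2}$. By Lemma~\ref{lembounded}, it suffices to show that
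\begin{equation}\label{eqgoal}
\Sigma(\ba)\ll U^\ve Q^{\frac12}A\Big(U^4+AU^{-\frac1{8l^2}}\Big)
\end{equation}
when $\ba$ is bounded by $1$ and supported on a set $\mA\subset\mX$ of size $A$. For $A<U^4$ this follows from \eqref{eqsub}, so let $A\ge U^4$.

We apply Lemma~\ref{lemcomplete} for each $u\in\mU$ and average over $u$. If $(v,Q)>1$, separation leaves only the terms $a=a'$ in \eqref{eqgbound}. These $v$ contribute $O(Q^{1/2+\ve}A)$ in total. If $(h,Q)=1$, then \eqref{eqghat}, \eqref{eqGauss} and Lemma~\ref{lemWeber} give
\[
|\widehat g(h)|\le Q^{\frac12}\sum_{a'\in\mA}|T(a',h)|,\qquad
T(a',h)=\sum_{a\in\mA}e_{q_1}(-aq_2\ol h)\,\psi_a(a',h),
\]
where
\[
\psi_a(a',h)=\alpha_a\K\big(aa'q_2^2\ol h^{\,2};q_1\big)e_{q_2}\big(b'(a-a')^2\ol h\big),\qquad b'\equiv-q_1\ol{4b}\pmod{q_2}.
\]
For a function $f(a',h)$, write
\[
\langle f\rangle=\frac1{AV|\mU|}\sum_{a'\in\mA}\sum_{\substack{v\le V\\(v,Q)=1}}\sum_{u\in\mU}f(a',uv).
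\]
Take $r=l$ if $q_1>1$, and $r=1$ if $q_1=1$. Since $\langle1\rangle\le1$, H\"older's inequality yields
\begin{equation}\label{eqHolder}
\Sigma(\ba)\ll Q^{\frac12}A\Big(U^{1+\ve}+\big\langle|T|^{2r}\big\rangle^{\frac1{2r}}\Big).
\end{equation}

We next remove the character modulo $q_1$ from $T$. Let $R(s)$ be the number of tuples $(a_1,\dots,a_r)\in\mA^r$ with sum congruent to $s$ modulo $q_1$. Let $T_s$ be the sum of $\psi_{a_1}\cdots\psi_{a_r}$ over these tuples. Then
\[
T^r=\sum_{s\bmod q_1}e_{q_1}(-sq_2\ol h)T_s,\qquad\sum_sR(s)=A^r.
\]
The Cauchy--Schwarz inequality with weights $R(s)$ gives
\begin{equation}\label{eqweighted}
|T|^{2r}\le A^r\sum_{R(s)>0}\frac{|T_s|^2}{R(s)}
=A^{2r}\sum_{\bm a\in\mA^{2r}}P(\bm a)\prod_{i=1}^r\psi_{a_i}\ol{\psi_{a_{i+r}}}.
\end{equation}
Here $P(\bm a)=A^{-r}R(s)^{-1}$ if both halves of $\bm a$ have sum $s$ modulo $q_1$, and $P(\bm a)=0$ if their sums differ. The weights ensure, for any set $\mA$, that
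\[
\sum_{\bm a}P(\bm a)=1,\qquad\sum_{\bm a}P(\bm a)^2\le q_1A^{-2r}.
\]
There are $O(A^r)$ tuples $\bm a$ in which no entry occurs exactly once. By the Cauchy--Schwarz inequality, their total weight is $O((q_1A^{-r})^{1/2})$. This is $O(U^{-1})$ for both choices of $r$, so these tuples contribute $O(A^{2r}U^{\ve-1})$ to \eqref{eqweighted}.

Fix any other tuple $\bm a$, and let $G$ be as in Lemma~\ref{lemfreq}. Up to a constant of modulus at most $1$, the product in \eqref{eqweighted} equals $G(z\ol h^{\,2})e_{q_2}(z\ol h)$, where $z=z(a')$ is defined by
\[
z\equiv a'q_2^2\pmod{q_1},\qquad z\equiv b'\sum_{i=1}^r\big((a_i-a')^2-(a_{i+r}-a')^2\big)\pmod{q_2}.
\]
The map $a'\mapsto z(a')$ is injective on $\mA$. For $q_1>1$, this holds because the elements of $\mA$ are distinct modulo $q_1$. For $q_1=1$, we have $z=b'(a_1-a_2)(a_1+a_2-2a')$, and $2b'(a_1-a_2)$ is a unit.

Lemma~\ref{lemfreq} therefore shows that the average $\langle\cdot\rangle$ of this product is $O(U^{\ve-1/(4l)})$. Summing against $P$, we conclude that
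\[
\big\langle|T|^{2r}\big\rangle\ll A^{2r}U^{\ve-\frac1{4l}}.
\]
As $r\le l$, inserting this in \eqref{eqHolder} proves \eqref{eqgoal}.\qed

\section{Proof of Theorem~\ref{thmsf}}

For squarefree moduli the primes $u$ are not needed, and one moment suffices.

\subsection{A maximal estimate}
\begin{lemma}\label{lemmax}
Let $Q$ be squarefree and $r\ge2$. Let $\mA\subset[1,M]$ consist of $A$ integers coprime to $Q$, let $|\alpha_m|\le1$, and put
\[
W(z)=\sup_{\theta\in\mathbb R}\Big|\sum_{m\in\mA}\alpha_me(m\theta)\K(mz;Q)\Big|.
\]
Then
\[
\ssum_{z\bmod Q}W(z)^{2r}\ll Q^\ve A\big(QM^r+Q^{\frac12}M^{2r-1}\big).
\]
\end{lemma}

\begin{proof}
The $r$-th power of the sum over $m$ is a trigonometric polynomial in $\theta$ with at most $rM$ frequencies. Its squared modulus is at most $rM$ times the sum of the squared moduli of its coefficients. Hence
\[
\ssum_{z\bmod Q}W(z)^{2r}\le rM\sum_{\substack{\bm m\in\mA^{2r}\\ m_1+\dots+m_r=m_{r+1}+\dots+m_{2r}}}
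\Big|\ssum_{z\bmod Q}\prod_{i=1}^{2r}\K(m_iz;Q)\Big|.
\]
The tuples in which no entry occurs exactly once contribute $O(MA^rQ^{1+\ve})$, which is acceptable.

For the rest, we may assume by symmetry that $m_1$ occurs exactly once. Fix $m_1$, in one of $A$ ways, and put $t_i=m_i-m_1$ for $2\le i\le2r$. Then $0<|t_i|<M$, and the $t_i$ satisfy one linear equation with coefficients $\pm1$. By Lemma~\ref{lemprod}, the sum over $z$ is
\[
\ll Q^{\frac12+\ve}\prod_{i=2}^{2r}(t_i,Q)^{\frac12}.
\]
Once $t_2,\dots,t_{2r-2}$ are given, the last two variables determine each other. By the Cauchy--Schwarz inequality, the sum of their two factors' product is $O(MQ^\ve)$. Each of the other $2r-3$ variables also gives a factor $O(MQ^\ve)$. These tuples therefore contribute $O(AQ^{1/2+\ve}M^{2r-1})$.
\end{proof}

\subsection{Completion of the proof}
The bound \eqref{eqsf} says that the squared operator norm is $O(q^\ve D)$, where
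\[
D=N+q^{\frac12}\big(NM^r+NM^{2r-1}q^{-\frac12}\big)^{\frac1{2r}}.
\]
This quantity increases with $M$ and $q$, and the hypotheses are preserved when $(M,q)$ is replaced by $(\lfloor M/d\rfloor,q/d)$. By \eqref{eqnoncop}, we may restrict to $(m,q)=1$.

We use the splitting $q=q\cdot1$ and the set $\mX=\{cm:m\le M,\ (m,q)=1\}$, with coefficients indexed by $m$. If $N>q/2$, the result follows from \eqref{eqconc} with $s=1$, since $Mq^{1/2}\le q$. Otherwise, put $H=\lfloor q/(2N)\rfloor$. By Lemma~\ref{lembounded}, we must show that $\Sigma(\ba)\ll q^\ve AD$ when $\ba$ is bounded by $1$ and supported on a set $\mA$ of $A\ge1$ such integers $m$. Lemma~\ref{lemcomplete} gives
\[
\Sigma(\ba)\ll AN+\sum_{\substack{d\mid q\\ d\le H}}S_d,\qquad
S_d=\frac1H\sum_{\substack{h\le H\\(h,q)=d}}|\widehat g(h)|.
\]

Fix $d$, and put $Q=q/d$ and $V=H/d$. Then $Q\ge2N>M$ and $1\le V\asymp Q/N$. We insert Lemma~\ref{lemWeber} into \eqref{eqghat} and detect $m\equiv m'\pmod d$ by an average of additive characters. Every character in $m$ is absorbed by the supremum defining $W$, so
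\[
S_d\le\frac{Q^{1/2}}V\sum_{m'\in\mA}\sum_{\substack{v\le V\\(v,Q)=1}}W\big(c^2\ol d^{\,4}m'\ol v^{\,2}\big).
\]
The set $\mZ=c^2\ol d^{\,4}\mA$ has $A$ elements modulo $Q$, and the divisor bound gives
\[
\mathsf E(\mZ)\ll q^\ve A^2(1+M^2/Q)\ll q^\ve A^2d.
\]
We apply Lemma~\ref{lemmerge} with the splitting $Q=Q\cdot1$ and $k=r$, and then Lemma~\ref{lemmax}. Since $A\le N$, this yields
\begin{align*}
S_d&\ll q^\ve AQ^{\frac12}\Big(\frac{d^{1/2}N}{AQ}\cdot A\big(QM^r+Q^{\frac12}M^{2r-1}\big)\Big)^{\frac1{2r}}\\
&\le q^\ve Aq^{\frac12}d^{\frac1{2r}-\frac12}\big(NM^r+NM^{2r-1}q^{-\frac12}\big)^{\frac1{2r}}\le q^\ve AD.
\end{align*}
Summing over $d$ proves the theorem.\qed

\section{Estimation of the sums in progressions}

\subsection{Reduction to bilinear forms}
For $(b,d)=1$, the Voronoi formula \cite[Lemmas 2.3 and 2.4]{BFKMM} reads
\[
\sum_n\lambda(n)\Phi\Big(\frac nx\Big)e_d(bn)=\frac xd\sum_\pm\sum_{n\ge1}\lambda(n)\Phi_\pm\Big(\frac{nx}{d^2}\Big)e_d(\mp\ol bn).
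\]
The functions $\Phi_\pm$ depend only on $\Phi$ and the cusp form, and $\Phi_\pm(y)\ll_j(1+y)^{-j}$ for every $j\ge0$. Let $q\le x$ and $(a,q)=1$. We detect $n\equiv a\pmod q$ by primitive additive characters to the moduli $d\mid q$, apply this formula, and truncate at $N_d=d^2x^{\ve-1}$. This gives
\begin{equation}\label{eqVor}
E(x;q,a)=\frac xq\sum_{d\mid q}\sum_\pm d^{-\frac12}\sum_{n\le N_d}\beta_n^{d,\pm}\K(\pm an;d)+O(x^{-10}),
\end{equation}
where $\beta_n^{d,\pm}=\lambda(n)\Phi_\pm(nx/d^2)$ does not depend on $a$. By the Rankin--Selberg bound, $\sum_{n\le N_d}|\beta_n^{d,\pm}|^2\ll N_d$.

\subsection{Proof of Theorem~\ref{thmAP}}
Put $\kappa=1/(16l^3)=10\delta$ and $M=\lceil q^{5/l}\rceil$. If $\varphi(q)<M$, there is nothing to prove. Otherwise, let $\mM$ consist of $M$ reduced classes at which $|E(x;q,a)|$ is largest.

For $d\mid q$, divide $\mM$ into at most $q/d$ sets, each of whose elements are distinct modulo $d$. To each set we apply Theorem~\ref{thmmain} with modulus $d$, in the form \eqref{eqD}. Since
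\[
\frac qd\,d^{\frac4l}+Md^{-\kappa}\ll\frac qd\,Mq^{-\kappa},
\]
we obtain from \eqref{eqVor} that
\begin{align*}
\frac1M\sum_{a\in\mM}|E(x;q,a)|^2
&\ll x^\ve\Big(\frac xq\Big)^2\sum_{d\mid q}\frac{N_d}d\big(N_d+d^{\frac12}\big)\frac{q^{1-\kappa}}d\\
&\ll x^\ve\Big(\frac xq\Big)^2\Big(\frac{q^{3-\kappa}}{x^2}+\frac{q^{3/2-\kappa}}x\Big).
\end{align*}
For $q\le x^{2/3+\delta}$, the last bracket is $O(x^{3\delta-2\kappa/3})=O(x^{-3\delta})$. Thus the smallest value of $|E(x;q,a)|$ on $\mM$ is $O(x^{1-\delta}/q)$. The same bound then holds for every reduced class outside $\mM$, which leaves at most $M-1<q^{5/l}$ exceptions.\qed

\end{document}
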